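# Extended states in a three-dimensional system in a weak random magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cubic-lattice tight-binding model with independent random Peierls phases is studied analytically. For Gaussian phases of small but fixed variance, we prove that absolutely continuous spectrum almost surely covers any prescribed closed energy interval inside the band that avoids the band center. This holds both with and without an additional weak random scalar potential. Thus a metallic phase exists in a system whose only disorder is a random magnetic field. The proof follows a matrix-valued conductance form along a stochastic flow of the phases.

## I. INTRODUCTION

Disorder can localize electrons [1], and in three dimensions (3D) a mobility edge is expected to separate localized from extended states. A random magnetic field is an unusual source of disorder, since it scatters only through phases and breaks time-reversal symmetry at the same time.

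Numerical evidence for a transition caused by such a field alone was given in Ref. [2]. Kawarabayashi, Kramer and Ohtsuki [3] located its mobility edge close to the band edge. They found an exponent compatible with the value $\nu=1.45\pm0.09$ that they obtained with a strong scalar potential. The latter estimate has since been sharpened to $\nu\approx1.44$ [4,5]. In all these studies the metallic phase is inferred from finite samples. The rigorous work on lattice random fluxes in Refs. [6,7] concerns localization near the band edges in two dimensions.

For scalar disorder the situation changed in 2026. An OpenAI preprint [8] establishes purely absolutely continuous (a.c.) spectrum on an interval for a weak uniform potential in $d\ge3$. Related results on Gaussian potentials, finite volumes and diffusion are given or reviewed in Refs. [9,10]. These works treat real, diagonal disorder, for which the Green function is symmetric and transport is described by a resistor network. A Peierls phase is instead a nonlinear, sign-indefinite perturbation of rank two. Its self-energy is a matrix, and the associated network is neither scalar nor reversible.

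In this paper we prove that extended states exist in a weak 3D random magnetic field. The Hamiltonian is that of Ref. [3], with Gaussian disorder in place of uniform disorder. The advance is a theorem on the infinite system at fixed disorder. We do not determine $\nu$, and we do not reach completely random phases.

The multi-scale plan is due to Ref. [8]. From it we take:

- the exchange of artificial damping for randomness, with a self-energy that is reset between scales;
- the control of fourth moments, of a product of two retarded Green functions, and of a Ward-identity Laplacian;
- the later repair of failures by removing damping nearby, and the recursion that counts failures;
- the final rank argument.

Precursors include Refs. [11,12], and a commutator energy for scalar voltages is evolved in Ref. [10]. The new ingredients here are a matrix-valued energy with an exact dissipation identity, a drift that keeps the flow regular on every sample, and a repair that proceeds by rank-one steps. No theorem of Refs. [8–12] is assumed.

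Section II states the result. Section III sets up the induction and verifies its first step. Sections IV and V carry out the change of scale, and Section VI passes to the infinite system. Section VII contains a discussion.

## II. MODEL

For a bond $a=(x,x+e_j)$ of $\mathbb Z^3$, let $\iota_a$ embed $\mathbb C^2$ as the functions on its endpoints. The Hamiltonian is

$$H=\sum_a\iota_aV(\Theta_a)\iota_a^*+w\sum_x\Theta_x|x\rangle\langle x|,\qquad V(\theta)=\begin{pmatrix}0&e^{i\theta}\\ e^{-i\theta}&0\end{pmatrix}.\tag{1}$$

All $\Theta$'s are independent centered Gaussians of variance $\lambda^2$. The purely magnetic case is $w=0$. The uniform phases of Ref. [3] correspond to $\lambda\to\infty$.

**Theorem.** *Let $I\subset(-6,6)\setminus\{0\}$ be a compact interval of positive length, and let $w\ge0$. There is $\lambda_0(I,w)>0$ such that the following holds almost surely for each $0<\lambda<\lambda_0$. For Lebesgue-almost every $E\in I$ there is a site $x$ with*
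$$\operatorname{Im}\langle x|(H-E-i0)^{-1}|x\rangle>0 .$$
*In particular, $I\subset\sigma_{\rm ac}(H)$.*

We write the proof for $w=0$. The changes for $w>0$ are given at the end of Section VI.

Throughout, $\operatorname{Im}X=(X-X^*)/2i$ and $\langle x\rangle=1+|x|$. The Hilbert–Schmidt norm of a block is $|\cdot|$, the $\ell^p$ norm of an array of blocks is $\|\cdot\|_p$, and the operator norm is $\|\cdot\|$.

## III. SCALING STUDY OF DAMPED SYSTEMS

### A. States

Fix $E\in I$ and work on a torus of side $M$. A *state* consists of:

- a Hermitian $2\times2$ matrix $h_a$ on each bond, with $\|h_a\|\le3$;
- a set $A$ of *open* bonds, the others being *closed*;
- for each $a\in A$, a damping $\tau_a>0$, a Hermitian unitary $J_a$, and a matrix $m_a$ with $q_a=\operatorname{Im}m_a>0$.

Put $\Gamma_a=J_aq_aJ_a$, $D=\bigoplus_A\tau_a\Gamma_a$, $\iota=(\iota_a)_{a\in A}$, and

$$\mathcal H=\sum_a\iota_ah_a\iota_a^*-E-\sum_{a\in A}\tau_a\,\iota_aJ_am_aJ_a\iota_a^* .$$

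Since $\operatorname{Im}\mathcal H=-\iota D\iota^*$, vectors in $\mathcal N=\ker\mathcal H$ vanish on open bonds, and $\mathcal N=\ker\mathcal H^*$. Let $G$ be the inverse of $\mathcal H$ on $\mathcal N^\perp$, extended by zero, and let $g=\iota^*G\iota$. Equivalently, $gv=\iota^*\Psi$ for any solution of $\mathcal H\Psi=\iota v$. The Ward identity is

$$\operatorname{Im}g=g^*Dg=gDg^*,\qquad\text{whence}\quad\|D^{1/2}gD^{1/2}\|\le1.\tag{2}$$

A *voltage* is a block-diagonal matrix $u=\bigoplus_Au_a$ with arbitrary complex blocks. Its energy is

$$\mathcal E(u)=\tfrac12\|D^{1/2}\Delta D^{1/2}\|_2^2,\qquad\Delta=ug-g\hat u,\qquad\hat u_a=J_au_aJ_a.\tag{3}$$

A scalar function $F$ on sites defines the voltage $F_a=F(x)\mathbf 1$ for $a=(x,x+e_j)$. Constant scalars have $\Delta=0$. We compare $\mathcal E$ with

$$\mathcal D_\tau(u)=\min_{u=\alpha+F}W(\alpha,F),\qquad W(\alpha,F)=\tau\|\alpha\|_2^2+\|\nabla F\|_2^2 .$$

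Finally, set $S_a=\sum_b|g_{ab}|^4$ and $(\mathcal K_\tau X)_a=\tau\sum_bg_{ab}X_bg_{ba}$. Every statement about rows of $g$ is also understood for columns, with the same proof.

Write $\kappa=\tau^{1/20}$. A state with all $\tau_a=\tau$ is *$(\tau,K)$-regular* if

- **(R1)** $|g_{aa}-m_a|\le\kappa^{1/2}$;
- **(R2)** $S_a\le\kappa/\tau$;
- **(R3)** $\|\mathcal K_\tau\|_{\ell^2\to\ell^2}\le\kappa^{1/8}$;
- **(R4)** $|g_{ab}|\le K\langle a-b\rangle^{-1/400}$ and $q_a\ge2K^{-1/2}$;
- **(R5)** $K\mathcal E\ge\mathcal D_\tau$.

### B. Scales

For a small $\gamma>0$, let $\tau_k=\tau_0^{(1+\gamma)^k}$ for $0\le k\le n$, and put $\eta=\tau_n$. For large $n$, continuity gives $\tau_0\in(\lambda^2,2\lambda^2)$ with $\tau_0=\lambda^2+\eta$. Take $M=\lceil\eta^{-10}\rceil$.

**Proposition.** *There is $K_0=K_0(I)$ with the following property for small $\lambda$ and large $n$. Jointly with independent $N(0,\lambda^2)$ variables $\Theta_a$, one can construct an $(\eta,2K_0)$-regular state in which at least half the bonds are open. With probability tending to one as $n\to\infty$, it has $h_a=V(\Theta_a)$ on every bond.*

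Stage $k$ of the construction passes from $\tau=\tau_k$ to $\tau'=\tau_{k+1}$. Within a stage we use

$$N=\tau/\tau'=\tau^{-\gamma},\qquad R=\tau^{-3},\qquad L=\lceil\log^2\tau\rceil,\qquad\varepsilon=\tau^{1/2000}.$$

Each stage increases $K$ by at most the factor $1+\varepsilon^{1/4}$, so $K\le2K_0$ throughout.

Constants $C,c>0$ depend only on $I$. We write $X\prec Y$ for $X\le N^CY$, where $C$ is independent of $\gamma$. We choose $\gamma$ so small that each of the finitely many explicit positive powers of $\tau$ below outweighs these losses. Then we choose $\lambda_0$ small. In particular $L\prec1$.

Partition the torus into *tiles*, boxes with sides between $R$ and $2R$. For a tile $Q$ put $\omega_Q(x)=(1+\operatorname{dist}(x,Q)/R)^{-4}$, so that $\sum_Q\omega_Q\le C$. Let $W_Q$ be $W$ with each summand weighted by $\omega_Q$.

A stage consists of a *sweep*, then at most one *clearing* per tile, then a *retuning*. Clearings are made only if $\tau^2\ge\eta$. They alone close bonds, and they obey the following rule.

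**(G)** A clearing closes at most $\tau^{-1.1}$ bonds, all within distance $R$ of its tile.

Thus the density of closed bonds remains small.

An open bond carries a phase $\theta_a$ and an unspent variance $s_a$, and $h_a=e^{-s_a/2}V(\theta_a)$. At the beginning of a stage, $s_a=\tau-\eta$ and $J_a=V'(\theta_a)$.

### C. The first scale

Let $\tau=\tau_0$, open all bonds, and set $\theta_a=0$. Let $H_0$ be the free Hamiltonian, with symbol $e(k)=2\sum_j\cos k_j$. In terms of Bessel functions $\mathsf J_l$, its Green function is

$$G_0(x;\zeta)=i\int_0^\infty e^{i\zeta t}\prod_j(-i)^{x_j}\mathsf J_{x_j}(2t)\,dt.\tag{4}$$

Let $m_a$ have diagonal entries $g_0=G_0(0;E+i0)$ and off-diagonal entries $g_1=G_0(e_1;E+i0)$. Since $\operatorname{Im}g_0\ge c$ and $\operatorname{Im}g_1=(E/6)\operatorname{Im}g_0$, we have $q_a\ge c$. Moreover,

$$\mathcal H=(e^{-\lambda^2/2}+\tau g_1)(H_0-\zeta),$$

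where $\zeta=E+O(\tau)$ and $\operatorname{Im}\zeta=\tau(6-E^2/6)\operatorname{Im}g_0+O(\tau^2)$. Finite-size corrections to the momentum integrals below are exponentially small, because $M\ge\tau^{-10}$.

*(R1), (R4) and (R2).* For bounded $x$ the integrand in (4) is $O(\langle t\rangle^{-3/2})$. This gives $|g_{aa}-m_a|\le C\tau^{1/2}$.

The classical bound $|\mathsf J_l(t)|\le\min(1,C|t^2-l^2|^{-1/4})$ [13] gives $\|\mathsf J_l\|_{L^3}\le C\langle l\rangle^{-1/6}$. Hence $|G_0(x;\zeta)|\le C\langle x\rangle^{-1/6}$. Splitting the sum at $|x|=\tau^{-0.3}$ and using (2), we get $S_a\le C\tau^{-0.9}$.

*(R3).* Put $r(k)=(e(k)-\zeta)^{-1}$. The Fourier multiplier of $\mathcal K_\tau$ has entries proportional to $\tau\int e^{ik\cdot y}r(k)r(k+p)\,dk$, with $y$ bounded. Write both factors as time integrals. Up to phases, the $k$ integral becomes $\prod_j\mathsf J_{y_j}(2|t+se^{ip_j}|)$. With $z=\max_j|\cos(p_j/2)|$, the entry is therefore at most

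$$C\tau\iint e^{-c\tau(t+s)}\langle t-s\rangle^{-1}\bigl(z(t+s)\bigr)^{-1/2}dt\,ds\le C(\tau/z)^{1/2}|\log\tau|.\tag{5}$$

This suffices if $z\ge|E|/12$. Otherwise $|e(k)+e(k+p)|\le|E|$, so at every $k$ one of the two factors $r$ is bounded. The entry is then at most $C\tau\|r\|_{L^2}\le C\tau^{1/2}$.

*(R5).* The symbol of $g$ is proportional to $r(k)v(k)v(k)^*$, where $v(k)=\bigoplus_j(1,e^{ik_j})^T$. Let $u^j(p)$ be the Fourier transform of $u$ on the bonds of direction $j$.

Project the kernel $\Delta(k+p,k)$ on the left orthogonally to $v(k+p)$. This removes the term $g\hat u$. The squared norm of what remains is comparable to $|r(k)|^2$ times the sum of squared differences of the six numbers

$$u^j_{11}+u^j_{12}e^{ik_j},\qquad e^{-ip_j}\bigl(u^j_{22}+u^j_{21}e^{-ik_j}\bigr),\qquad j=1,2,3.\tag{6}$$

Each difference involves at most two momenta $k_j,k_l$. The integral of $\tau|r|^2$ over the third momentum is at least $c$ whenever $|E-2\cos k_j-2\cos k_l|<2$. This set contains a disk of radius $c$, on which $1,e^{\pm ik_j},e^{\pm ik_l}$ are uniformly linearly independent.

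Define $f(x)=u^1_{11}(x)$ and $u^f_a=\operatorname{diag}(f(x),f(x+e_j))$. We have shown that $\tau\|u-u^f\|_2^2\le C\mathcal E(u)$. Since (2) gives $\mathcal E(\alpha)\le C\tau\|\alpha\|_2^2$, it follows that $\mathcal E(u^f)\le C\mathcal E(u)$.

On the other hand,

$$\mathcal E(u^f)\ge c\tau\sum_{x,y}P(x-y)|f(x)-f(y)|^2,$$

where $P$ is the probability kernel proportional to $|G_0|^2$ convolved with one nearest-neighbor step. The bound (5) also holds for $\tau\int r(k)\overline{r(k+p)}\,dk$, with $z=\max_j|\sin(p_j/2)|$. So $|\hat P(p)|\le1/2$ for $|p|\ge\tau^{1/2}$.

The inequality $1-\cos lx\le l^2(1-\cos x)$ now yields $\tau(1-\operatorname{Re}\hat P(p))\ge c\min(\tau,|p|^2)$. Taking $F$ to be the part of $f$ with $|p|\le\tau^{1/2}$ proves (R5).

The initial state is thus $(\tau_0,K_0)$-regular, with $K_0$ depending only on $I$.

## IV. STOCHASTIC EQUATION-OF-MOTION METHOD

### A. Flows and a priori bounds

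In a *flow on $B\subset A$*, the matrices $m_a,J_a$ are frozen, and for $a\in B$

$$d\tau_a=-dt,\qquad ds_a=-\varsigma^2dt,\qquad d\theta_a=\varsigma\,d\xi_a .$$

Here $\xi_a$ is a Brownian motion $\beta_a$ plus a drift to be chosen below. The $\beta_a$ are independent. We use two kinds of flow.

- A **sweep** has $B=A$ and $\varsigma=1$. It lowers the common damping $\tau_t$ from $\tau$ to $\tau'$.
- A **closing** has $|B|\prec\kappa^{-1/3}/\tau$ and $\varsigma^2=1-\eta/\tau'$. It lowers the damping on $B$ from $\tau'$ to zero, after which $B$ is closed.

The *true phase* $\Theta_a$ accumulates $\varsigma\,d\beta_a$, without the drift. The true phases are orthogonal continuous martingales, each with total quadratic variation exactly $\lambda^2$. Their final values are therefore independent $N(0,\lambda^2)$ variables.

An open bond is *faulty* if $\theta_a\ne\Theta_a$. A closed bond is faulty if $h_a\ne V(\Theta_a)$.

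Since $V''=-V$, we have $dh_a=\tilde J_ad\xi_a$ with $\tilde J_a=\varsigma e^{-s_a/2}V'(\theta_a)$. Itô's formula gives

$$dg=-\sum_{a\in B}g_{\cdot a}\tilde J_ag_{a\cdot}\,d\xi_a+g\rho g\,dt,\qquad\rho_a=\mathbf 1_B(a)\bigl(\tilde J_ag_{aa}\tilde J_a-J_am_aJ_a\bigr).\tag{7}$$

We run the stage until one of the following inequalities is saturated, and we shall show that this never happens:

$$|g_{ab}-g_{ab}^{\rm start}|\le\kappa^{0.3},\quad|\theta_a-\theta_a^{\rm start}|\le\tau^{0.4},\quad S_a\le N^{1/2}\kappa/\tau,\quad\|\mathcal K_\tau\|\le2\kappa^{1/8}.\tag{8}$$

While (8) holds, the resolvent identity bounds $G$ in terms of $g$ and of the value of $G$ at the start of the flow. So $\mathcal N$ is constant during a flow, and (7) is valid up to the end of a closing. Also $|\tilde J_a-J_a|\le C\tau^{0.4}$ and $|\rho_a|\le C\kappa^{0.3}$.

Put $p_{ab}=\tau(|g_{ab}|^2+|g_{ba}|^2)$. By (2), (8) and Cauchy–Schwarz,

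$$p_{ab}\le C\tau,\qquad\sum_bp_{ab}\prec1,\qquad\sum_bp_{ab}^2\prec\tau\kappa,\qquad\sum_{b\in B}p_{ab}\prec\kappa^{1/3}\ \text{ in a closing}.\tag{9}$$

Let $f_b$ be $|g_{ab}|$ or $|g_{ba}|$, regarded as a diagonal matrix. Then

$$\|g\|\prec\tau^{-1},\qquad\|fg\|^2+\|fg^*\|^2\prec\kappa^{1/3}\tau^{-2}.\tag{10}$$

In a sweep the first bound is (2). In a closing, Hölder's inequality gives $\|g_{BB}\|\prec|B|^{3/4}(\kappa/\tau)^{1/4}\prec\tau^{-1}$, and (2) then bounds the other three blocks.

For the second bound, (2) shows that the columns with damping at least $\tau'$ contribute $\prec\tau^{-1}\|f(\operatorname{Im}g)f\|_2\prec\kappa^{1/2}\tau^{-2}$. The columns being closed contribute at most $\|fg\mathbf 1_B\|_2^2\prec\kappa^{1/3}\tau^{-2}$.

*Locality.* Suppose $\mathcal H\Psi$ or $\mathcal H^*\Psi$ is supported on one bond $a_0$. Let $d(x)$ be the lattice distance from $a_0$ when only open bonds with $\tau_a\ge\tau'$ are counted. By (G), a self-avoiding path of length $l$ has at most

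$$C\sum_{j\le k}\tau_j^{-1.1}(1+l\tau_j^3)\le C\tau^{-1.1}+l/2$$

uncounted bonds.

Now expand $\operatorname{Im}\langle(e^{c\tau'd}-1)\Psi,\mathcal H\Psi\rangle=0$, or its analog for $\mathcal H^*$, bond by bond. The weight varies only across counted bonds, where the error is absorbed by $D_a\ge c\tau'$. This gives

$$\sum_ae^{c\tau'd(a)}\langle\Psi_a,D_a\Psi_a\rangle\le2\sum_a\langle\Psi_a,D_a\Psi_a\rangle,\qquad\Psi_a=\iota_a^*\Psi .$$

Hence, if $\tau_a\ge\tau'$ and $|a-a_0|\ge R$,

$$|\Psi_a|\le e^{-\tau^2|a-a_0|}\,\|D^{1/2}\iota^*\Psi\|_2.\tag{11}$$

In particular, $g$ decays exponentially beyond distance $R$. An operation on bonds within distance $R$ of $Q$ therefore has exponentially small effect beyond distance $10R$. Inside that distance $\omega_Q\ge c$. This justifies the factors $\omega_Q$ inserted below.

### B. Steering the noise

Split $B$ into groups: the tiles in a sweep, and a single group in a closing.

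**Lemma.** *For each group let $Y_a$ be Hermitian matrices that depend smoothly on time and on the phases, with $\int\sum_a\operatorname{Tr}Y_a^2\,dt\le\tau^{-C}$. The drifts can be chosen so that, almost surely, for every group and at all times,*
$$X:=\int\sum_aY_a\,d\xi_a-\frac12\int\sum_aY_a^2\,dt\le2L .$$
*The drift on a group is zero until a stopping time, at which we say that the group fails. Given the past, any $j$ prescribed groups all fail with probability at most $e^{-jL/2}$.*

*Proof.* We combine the trace exponential [14] with a Doob transform. Put $z_a=\operatorname{Tr}(e^X-1)Y_a$ and $\Phi=\tau^{-C}+\int\sum_az_a\,d\xi_a$. The second derivative of $\operatorname{Tr}e^X$ in direction $Y$ is at most $\operatorname{Tr}e^XY^2$. Itô's formula therefore gives

$$0\le\operatorname{Tr}(e^X-1-X)\le\Phi .$$

The group fails when $\Phi$ first reaches $e^L$. From then on, set

$$d\xi_a=d\beta_a-\frac{z_a\,dt}{2e^L-\Phi}.$$

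Then $(2e^L-\Phi)^{-1}$ is a positive local martingale and cannot explode. Thus the finite system of equations is solvable, $\Phi<2e^L$, and $X\le2L$.

The processes $\Phi$ of different groups, stopped at their failure times, are bounded nonnegative orthogonal martingales. Their product is a martingale, and Markov's inequality gives the probability bound. ∎

Let $y_a$ be Hermitian forms, $W$ a fixed positive form and $r>0$. Taking $Y_a=\pm(L/r)W^{-1/2}y_aW^{-1/2}$, we obtain for all $u$

$$\Bigl|\int\sum_ay_a(u)\,d\xi_a\Bigr|\le2rW(u)+\frac Lr\int\sum_a\|y_a(u,\cdot)\|_{W^*}^2\,dt,\tag{12}$$

where $W^*$ denotes the dual norm. In particular, a scalar stochastic integral with quadratic variation $\prec r^2$ is $\prec r$. By Hermitian dilation, the same holds for a matrix integral if $\int\|\sum y_ay_a^*\|\,dt$ and $\int\|\sum y_a^*y_a\|\,dt$ are $\prec r^2$.

In each flow we apply the lemma to the direct sum of all the stochastic integrals used below, with their weights $\omega_Q$. The trace condition follows from (9) and (11), since all weights are polynomial in the distance and in $1/\tau$. The resulting estimates hold whether or not any group fails.

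### C. Entries and the operator $\mathcal K$

The phase increments are $\prec\tau^{1/2}$.

The stochastic part of $g_{ab}$ due to the group at $Q$ has quadratic variation $\prec\kappa\,\omega_Q(a)^2$. It is therefore $\prec\kappa^{1/2}\omega_Q(a)$. In a sweep the drift of $g_{ab}$ is at most $C\|\rho\|_\infty/\tau_t$. Gronwall's inequality and (R1) give $\|\rho\|_\infty\prec\kappa^{1/2}$, so every entry changes by $\prec\kappa^{1/2}$.

In a closing the integrated drift is $\prec\kappa^{0.3+1/3}$ by (9). Entries thus change by $\prec\kappa^{1/2}\omega_Q(a)$.

There are three contributions to the change of $\mathcal K_\tau$.

1. By (10), the rows of $g\rho g$ have $\ell^2$ norm $\prec\kappa^{0.3}\tau^{-3/2}$. By the Schur test this term contributes $\prec\kappa^{0.3}$.
2. The Itô term is $X\mapsto\tau^{-1}\mathcal K_\tau(\mathbf 1_B\tilde J(\mathcal K_\tau X)\tilde J)$. It contributes at most $4\kappa^{1/4}$.
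3. In components, the coefficient $y_a$ of $d\xi_a$ is a bounded sum of matrices $\tau\operatorname{diag}(g_{\cdot a})\,g^T\operatorname{diag}(g_{a\cdot})$ and their transposes. By (9) and (10), $\|\sum y_ay_a^*\|+\|\sum y_a^*y_a\|\prec\kappa^{1/3}/\tau$.

So $\mathcal K_\tau$ changes by $\prec\kappa^{1/6}$ in a sweep. In a closing the same bound holds for $\omega_Q^{-1/2}(\delta\mathcal K_\tau)\omega_Q^{-1/2}$.

### D. The energy

**Noise coefficients.** By (2), the derivative of $\mathcal E(u)$ along $\delta g=g_{\cdot a}Xg_{a\cdot}$ is

$$\begin{aligned}y_a^X(u)=\operatorname{Re}\operatorname{Tr}\bigl[&Du\,g_{\cdot a}X(\operatorname{Im}g)_{a\cdot}u^*+(\operatorname{Im}g)_{\cdot a}Xg_{a\cdot}\hat uD\hat u^*\\&-Xg_{a\cdot}D\hat u^*g^*Du\,g_{\cdot a}-Xg_{a\cdot}\hat uDg^*u^*Dg_{\cdot a}\bigr].\end{aligned}\tag{13}$$

In the polarized form $y_a^X(u,u')$, constant scalars may be subtracted separately from $u$ and $u'$. For $u=\alpha+F$ put

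$$U_a=\sum_ip_{ai}|u_i-F_a|^2 .$$

Then (10) gives, for any constant $\bar F$,

$$|y_a^X(u,u')|^2\prec|X|^2\,U_a\sum_ip_{ai}|u'_i-\bar F|^2.\tag{14}$$

Dimension three enters through the Sobolev inequality $\|F-\bar F\|_6\le C\|\nabla F\|_2$. It holds uniformly on boxes of bounded aspect ratio, with $\bar F$ the mean of $F$.

We test $y_a=y_a^{\tilde J_a}$ against $u'=\alpha'+F'$, for $a$ near $Q$.

- For $F'$, use (14), the Sobolev inequality on a box around $Q$, and $\|p_{a\cdot}\|_{3/2}\prec\tau^{1/3}$.
- For $\alpha'$, use Cauchy–Schwarz in the first line of (13) and the second bound of (10) in the second line.

Up to exponentially small multiples of $W_Q$, this yields

$$\|y_a(u,\cdot)\|_{W_Q^*}^2\prec\kappa^{1/3}U_a+\tau^{-1}\sum_ip_{ai}^2|u_i-F_a|^2\prec U_a.\tag{15}$$

Here the forms act on pairs $(\alpha,F)$, with $F$ taken modulo constants.

The drift of $\mathcal E(u)$ is the sum over $a\in B$ of

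$$y_a^{\rho_a}(u)+\tfrac12\|D^{1/2}\Delta_a^{\tilde J_a}D^{1/2}\|_2^2-\tfrac12\|\Gamma_a^{1/2}\Delta_{a\cdot}D^{1/2}\|_2^2-\tfrac12\|D^{1/2}\Delta_{\cdot a}\Gamma_a^{1/2}\|_2^2,\tag{16}$$

where $\Delta_a^X=ug_{\cdot a}Xg_{a\cdot}-g_{\cdot a}Xg_{a\cdot}\hat u$. We have $\|D^{1/2}\Delta_a^XD^{1/2}\|_2^2\prec|X|^2U_a$, and the last two terms of (16) are $\prec U_a+|\alpha_a|^2$ in absolute value.

**Closings.** By (9) and the Sobolev inequality,

$$\tau\sum_{a\in B}U_a\prec\bigl(\kappa^{1/3}+\tau^{4/3}|B|+\tau|B|^{2/3}\bigr)W_Q\prec\kappa^{1/3}W_Q .$$

Combine this with (15), (16) and (12) for $r=\kappa^{1/6}$. A closing changes the energy by

$$|\delta\mathcal E(\alpha+F)|\prec\kappa^{1/6}W_Q(\alpha,F)\qquad\text{whenever }\alpha=0\text{ on }B.\tag{17}$$

**Sweeps.** Here $\tau\sum_aU_a\prec\mathcal E_t(F)+\tau\|\alpha\|_2^2\prec\mathcal E_t(u)+W$. We bound $\sum_{a,i}p_{ai}^2|u_i-F_a|^2$ in three parts.

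- The part due to $\alpha$ is $\prec\kappa W$.
- The part due to $F$ with $|a-i|\le\tau^{-1/4}$ is at most $C\tau^{3/4}\|\nabla F\|_2^2$.
- For larger $|a-i|$, (R4) and (8) give $p_{ai}\le C\tau^{1+1/800}$. This part is $\prec\tau^{1/800}\mathcal E_t(F)$.

Apply (12) with $r=\varepsilon$ and sum over tiles. The stochastic part of $\mathcal E_t(u)$ is

$$\prec\varepsilon\Bigl(\mathcal D_\tau(u)+\tau^{-1}\int_0^t\mathcal E_s(u)\,ds\Bigr).\tag{18}$$

The drift has an exact structure, and this is the reason for using matrix voltages. Define

$$(u,u')=\sum_a\operatorname{Tr}\Gamma_au_aq_au_a'^*,\qquad[u]^2=(u,u),$$

$$(\ell u)_a=(\Delta Dg^*)_{aa}q_a^{-1},\qquad(\ell'u)_a=-\Gamma_a^{-1}J_a(g^*D\Delta)_{aa}J_a .$$

Differentiating (3) in $u$ gives

$$\partial_u\mathcal E_t\cdot\delta u=\tau_t\operatorname{Re}(\delta u,\ell u+\ell'u).\tag{19}$$

By Cauchy–Schwarz and (2), $[\ell u]^2+[\ell'u]^2\le C\mathcal E_t(u)/\tau_t$.

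Since $\hat u_aJ_a=J_au_a$,

$$\Delta_a^{J_a}=\Delta_{\cdot a}J_ag_{a\cdot}+g_{\cdot a}J_a\Delta_{a\cdot}.$$

Replace $\tilde J_a$ by $J_a$ in (16) and expand the square. By (2), the two diagonal terms cancel the last two terms of (16), except for the difference $\operatorname{Im}g_{aa}-q_a$. The cross terms sum to

$$\sum_a\operatorname{Re}\operatorname{Tr}\,(g^*D\Delta)_{aa}J_a\bigl((\Delta Dg^*)_{aa}\bigr)^*J_a=-\operatorname{Re}(\ell'u,\ell u).$$

All discarded terms, including $y_a^{\rho_a}$, are $\prec\kappa^{0.3}(U_a+|\alpha_a|^2)$. Consequently

$$\mathcal E_t(u)=\mathcal E_0(u)-\int_0^t\operatorname{Re}(\ell'_su,\ell_su)\,ds+\mathcal R_t(u),\tag{20}$$

where the Hermitian form $\mathcal R_t$ obeys (18). Gronwall's inequality and (R5) give $\mathcal E_t\prec\mathcal E_0$. Hence $|\mathcal R_t(u,u')|^2\prec\varepsilon^2\mathcal E_0(u)\mathcal E_0(u')$.

The drift in (20) has no sign, but it becomes a square along a moving voltage. On each sample solve

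$$\dot u_s=\ell_su_s/\tau_s,\qquad u_t=u,$$

backward in time. This involves no anticipating stochastic integral, because $\mathcal E_s-\mathcal R_s$ is continuously differentiable. By (19) and (20),

$$\frac d{ds}(\mathcal E_s-\mathcal R_s)(u_s)=\tau_s^2[\dot u_s]^2-2\operatorname{Re}\mathcal R_s(\dot u_s,u_s).$$

Put $\mathcal I=\int_0^t\tau_s^2[\dot u_s]^2ds$. Cauchy–Schwarz gives $\int_0^t[\dot u_s]\,ds\le(\mathcal I/\tau_t)^{1/2}$. Also $\mathcal E_0(\cdot)\le C\tau[\cdot]^2$. So the terms involving $\mathcal R$ total $\prec\varepsilon(\mathcal E_0(u_0)+\mathcal I)$.

Applying (R5) to $u_0$, we find a scalar $F$ such that

$$\mathcal E_t(u)\ge(1-\varepsilon^{1/2})\Bigl\{\tau_t[u-u_0]^2+K^{-1}\bigl(\tau\|u_0-F\|_2^2+\|\nabla F\|_2^2\bigr)\Bigr\}.\tag{21}$$

By (R4), $K[\cdot]^2\ge4\|\cdot\|_2^2$. Since $\tau\ge2\tau'$, the sweep ends with

$$K\mathcal E\ge(1-\varepsilon^{1/2})\mathcal D_{\tau'}.\tag{22}$$

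### E. Fourth moments

Fix $a$. The rows of $g\rho g$ have supremum norm $\prec\kappa^{0.3}/\tau$, and hence $\ell^4$ norm $\prec\kappa^{0.3}\tau^{-5/4}$. This term changes $S_a$ by $\prec\kappa^{1.05}/\tau$.

The coefficient of $d\xi_i$ in $dS_a$ is at most $C|g_{ai}||(gv)_i|$, where $v_b=|g_{ab}|^2g_{ab}^*$. Hölder's inequality gives $\|gv\|_\infty\prec\kappa/\tau$ and $\|v\|_1\prec\kappa^{1/2}/\tau$.

In a sweep, (2) gives $\|gv\|_2^2\prec\tau^{-1}\|v\|_1\|gv\|_\infty$. The squared coefficients therefore sum to at most

$$CS_a^{1/2}\|gv\|_\infty\|gv\|_2\prec\kappa^{9/4}\tau^{-3}.$$

In a closing, (9) bounds the same sum by $\prec\kappa^{7/3}\tau^{-3}$. In both cases the stochastic part of $S_a$ is $\prec\kappa^{9/8}/\tau$.

The Itô term is at most $C\sum_{i\in B}\sum_bf_i|g_{ib}|^2f_b$, where now $f_b=|g_{ab}|^2$ and $\|f\|_2^2=S_a$. In a closing it is $\prec\kappa^{1/6}S_a/\tau$ by (9) and the Schur test. So a closing changes $S_a$ by $\prec\kappa^{1.05}\omega_Q(a)/\tau$.

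In a sweep we apply (21) to the voltage $u_b=f_b\mathbf 1$. Let $\bar F$ be the mean over the torus, and write

$$[f]^2=(f-u_0,f)+(u_0-F,f)+(F-\bar F,f)+(\bar F,f).$$

The Sobolev inequality, (21) and $\mathcal E_t(f)\le C\tau_tS_a$ give $|\bar F|\,|A|^{1/6}\le CS_a^{1/2}$. Since $S_a\ge c$, $\|f\|_1\prec\tau^{-1}$ and $M\ge\tau^{-10}$, the last term is at most $\varepsilon[f]^2$.

Cauchy–Schwarz on the other three terms gives

$$[f]^4\le(1+C\varepsilon^{1/2})\,\mathcal E_t(f)\Bigl(\frac{[f]^2}{\tau_t}+\frac{CS_a}\tau+C\|f\|_{6/5}^2\Bigr).\tag{23}$$

The conductances $\operatorname{Tr}D_ig_{ib}D_bg_{ib}^*$ are at least $c\tau_t^2|g_{ib}|^2$. By (2), their row and column sums equal $\operatorname{Tr}D_i\operatorname{Im}g_{ii}$. Hence

$$c\tau_t^2\sum_{i,b}f_i|g_{ib}|^2f_b\le(1+C\kappa^{0.3})\tau_t[f]^2-\mathcal E_t(f).$$

By (23) and $(1+x)^{-1}\ge1-x$, the leading terms on the right cancel. The Itô term is thus at most

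$$C\bigl(\varepsilon^{1/2}/\tau_t+1/\tau\bigr)S_a+C\|f\|_{6/5}^2 .$$

The coefficient of $S_a$ has a bounded time integral. Moreover,

$$\tau\|f\|_{6/5}^2\le\tau\|f\|_1^{4/3}\|f\|_2^{2/3}\prec\kappa^{1/3}\tau^{-2/3}\ll\kappa/\tau .$$

Gronwall's inequality gives $S_a\le C\kappa/\tau$ throughout the sweep.

## V. REMOVAL OF FAULTS

### A. Clearing a tile

After the sweep, visit the tiles in a fixed order. Skip $Q$ if it contains more than $N$ faulty bonds. Otherwise treat each of these bonds $a_0$ in turn:

1. If $a_0$ is open, close it by a closing with $B=\{a_0\}$.
2. Write $V(\Theta_{a_0})-h_{a_0}$ as the sum of its two rank-one spectral parts.
3. Insert these parts one at a time, as described below.

This never increases $\|h_{a_0}-V(\Theta_{a_0})\|$, so $\|h_{a_0}\|\le3$ is preserved.

Consider the insertion of $z\phi\phi^*$, with $z$ real. Put

$$\psi=\iota^*G\phi,\qquad\psi'=\iota^*G^*\phi,\qquad Z=\operatorname{Im}\langle\phi,G\phi\rangle=\langle\psi,D\psi\rangle=\langle\psi',D\psi'\rangle .$$

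Suppose that $Z=0$ or that $\phi\not\perp\mathcal N$. Then every equation $\mathcal H\Psi=\iota v$ has a solution orthogonal to $\phi$. The insertion leaves $g$ unchanged, and we make it at once.

Otherwise the insertion changes $g$ by

$$\delta g=-\frac{z\,\psi\psi'^*}{1+z\langle\phi,G\phi\rangle},\qquad\text{where}\quad\Bigl|\frac z{1+z\langle\phi,G\phi\rangle}\Bigr|\le\frac1Z.\tag{24}$$

We first make $\chi_a=|\psi_a|+|\psi'_a|$ uniformly small while keeping $Z$ of order one.

**An attempt.** Put $\sigma=\kappa^{1/6}/N$, and rescale $\phi$ so that $Z=1$. In round $j=0,1,\dots$, close the set

$$B_j=\{a\in A:\chi_a>4^j\sigma\}.$$

Abandon the attempt if a round ends with $Z\notin[1/2,2]$. The attempt succeeds when $B_j$ is empty. Completed closings are always kept.

Let $\mu_j=\tau'\sum_{B_j}\chi_a^2$ at the start of round $j$. Then $\mu_0\le C$, and we claim that

$$\mu_{j+1}\le\kappa^{1/2}\mu_j.\tag{25}$$

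Inductively, $|B_j|\le C/(\tau'\sigma^2)\prec\kappa^{-1/3}/\tau$, as required of a closing. By (11), $B_j$ lies within distance $R$ of $a_0$.

During the round,

$$d\psi=-\sum_{B_j}g_{\cdot a}\tilde J_a\psi_a\,d\xi_a+g\rho\psi\,dt,$$

and $\psi'$ obeys the same equation with $g^*$ and $\rho^*$. Add to (8) the condition $\tau'\sum_{B_j}\chi_a(t)^2\le100\mu_j$.

Apply (12), with $r=\sigma/16$, to the eight real components of $(\psi_a,\psi'_a)$. We obtain $\chi_a(t)\le\chi_a(0)+\sigma+v_a$, where

$$v_a\prec\int\Bigl(\frac1{\sigma\tau}\sum_{b\in B_j}p_{ab}\chi_b^2+|(g\rho\psi)_a|+|(g^*\rho^*\psi')_a|\Bigr)dt .$$

By (9) and (10),

$$\tau\|v\|_2^2\prec\kappa\sigma^{-2}\mu_j^2+\kappa^{0.6}\mu_j\prec\kappa^{0.6}\mu_j .$$

On $B_j$ we have $\chi(t)\le2\chi(0)+v$, so the added condition is never saturated. On $B_{j+1}$ we have $\chi\le2v$ at the end of the round. This proves (25).

A nonempty $B_j$ has $\mu_j\ge\tau'\sigma^2$. An attempt therefore has at most 50 rounds.

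**Chance of success.** We have

$$dZ=-\sum_{B_j}\operatorname{Im}(\psi_a'^*\tilde J_a\psi_a)\,d\xi_a+\operatorname{Im}(\psi'^*\rho\psi)\,dt .$$

Positivity of $\operatorname{Im}G$ gives $|\psi_a-\psi'_a|\le C\sqrt Z$. Since $\tilde J_a$ is Hermitian, the coefficient of $d\xi_a$ is at most $C\sqrt Z\,\chi_a$.

Stop when $Z$ leaves $[1/2,2]$ or a group fails. Up to that time the drift of $Z$ totals at most $C\kappa^{0.3}$. Its martingale part has quadratic variation at most $C\sum_j\mu_j\le C$. By a Brownian time change, this martingale stays in $[-1/4,1/4]$ with probability at least $c$. So, given the past, with probability at least $c$ either the attempt succeeds or a group fails.

Allow $L$ attempts per insertion, and abandon the clearing if they are exhausted. The clearing *fails* if this happens or if a group fails in one of its closings. Its conditional failure probability is at most $e^{-cL}$. A clearing contains $\prec1$ closings, which verifies (G).

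**The insertion.** After a successful attempt, $\chi_a\le C\sigma$ and $Z\in[1/2,2]$. By (10), (11) and (24), the insertion has the following effects.

- Entries of $g$ change by at most $C\sigma^2\omega_Q(a)$.
- The operator $\mathcal K_\tau$ changes by $\prec\sigma^2$, with the weights of Section IV C.
- The norm $S_a^{1/4}$ changes by at most $C\sigma(\sigma^2/\tau')^{1/4}\omega_Q(a)=CN^{-5/4}(\kappa/\tau)^{1/4}\omega_Q(a)$.

For the energy, (13) applies with $\psi$ and $\psi'^*$ in place of $g_{\cdot a}$ and $g_{a\cdot}$. The entries of $\iota^*(\operatorname{Im}G)\phi$ that appear there are bounded by $\chi$. Including the term quadratic in $\delta g$, we get

$$|\delta\mathcal E(u)|\prec\tau\sum_a\chi_a^2|u_a-\bar F|^2\prec(\sigma^2+\tau\|\chi\|_3^2)W_Q\prec\kappa^{1/3}W_Q.\tag{26}$$

### B. Completion of the stage

Each tile has $\prec1$ closings and at most $2N$ insertions. Summing with $\sum_Q\omega_Q\le C$, we find the following at every moment of the stage:

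- entries have changed by $\prec\kappa^{1/3}$;
- open phases have changed by $\prec\tau^{1/2}$;
- $\mathcal K_\tau$ has changed by $\prec\kappa^{1/6}$;
- $S_a\le C\kappa/\tau$.

So (8) is never saturated.

Given $u$ on the surviving bonds, choose $(\alpha,F)$ optimal for $\mathcal D_{\tau'}(u)$. Extend $\alpha$ by zero to the bonds just closed. Then (22), (17) and (26) give

$$K\mathcal E(u)\ge(1-2\varepsilon^{1/2})\mathcal D_{\tau'}(u).\tag{27}$$

**Retuning.** Put $TX=\mathcal K_{\tau'}(JXJ)$. By (2), $\|T\|_{\infty\to\infty}\le C$. By (11), the kernel of $T^{1000}$ has range $1000R$, up to exponentially small tails. Hence

$$\|T^{1000}\|_{\infty\to\infty}\le CR^{3/2}\kappa^{125}\le\tau .$$

With $r_a=g_{aa}-m_a$, replace $J_a$ by $V'(\theta_a)$ and $m$ by $m+\delta m$, where

$$\delta m=\sum_{j<1000}T^jr=O(\kappa^{0.3}).$$

The self-energy changes by a block-diagonal matrix $d=\tau'(J\,\delta m\,J+O(\tau^{0.4}))$. The new Green function satisfies $g'=g+g'dg$, and $\|gd\|\le C\kappa^{0.3}$. Therefore

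$$g'_{aa}-m_a-\delta m_a=(T^{1000}r)_a+O(\kappa^{0.6})=O(\kappa^{0.6}).$$

This is (R1) at scale $\tau'$.

Entries and $\mathcal K_{\tau'}$ change by $O(\kappa^{0.3})$, and rows change by $O(\kappa^{0.3}\tau'^{-1/4})$ in $\ell^4$. Thus

$$\tau'S_a\le C\kappa/N,\qquad\|\mathcal K_{\tau'}\|\le3\kappa^{1/8}/N .$$

These imply (R2) and (R3) at scale $\tau'$.

Condition (R4) holds with $K'=K(1+\varepsilon^{1/4})$. For $|a-b|\le R$, use $\kappa^{0.3}R^{1/400}=\tau^{0.0075}$. For larger distances, use (11). The change in $q_a$ is $O(\kappa^{0.3})$.

For the energy we use the identity

$$ug'-g'\hat u=(1+g'd)\,\Delta\,(1+dg')+g'(\hat ud-du)g' .$$

Here $\hat ud-du=\hat\alpha d-d\alpha$. For block-diagonal $X$, (2) and the Schur test give

$$\|D^{1/2}gXgD^{1/2}\|_2^2=\operatorname{Tr}X(\operatorname{Im}g)X^*\operatorname{Im}g\le C\|X\|_2^2/\tau',$$

and the same bound holds for $g'$. The change of $J$ alters $\hat u_a$ by $O(\tau^{0.4}|\alpha_a|)$.

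Hence $\mathcal E^{1/2}$ changes by at most $C\kappa^{0.3}(\mathcal E+\mathcal D_{\tau'})^{1/2}$. With (27), this proves (R5). The new state is $(\tau',K')$-regular.

### C. No faults survive

Say that a pair (stage, tile) fails if its sweep group or its clearing fails. By successive conditioning, a prescribed set of distinct pairs all fail with probability at most $\prod\pi_k$, where $\pi_k=\exp(-c\log^2\tau_k)$. In stage $k$, new faults arise only within distance $R_k=\tau_k^{-3}$ of a failing tile.

Fix $j_0$ so that $\Lambda=(1+\gamma)^{j_0}\ge12/\gamma$. Then $N_k\ge R_{k-j_0}^4$. Let $k$ be a stage with clearings. Call one of its tiles *dirty* if it contains a fault at the end of the stage. A dirty tile $Q$ satisfies one of two alternatives.

1. A tile within distance $2R_k$ of $Q$ failed in one of the last $j_0$ stages.
2. The tile $Q$ was skipped, and it contains more than $N_k$ faults that were already present after stage $k-j_0$.

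In the second case, $Q$ meets at least $cR_{k-j_0}$ dirty tiles of stage $k-j_0$. Among them we can choose $\lceil2\Lambda\rceil$ at mutual distances greater than $100R_{k-j_0}$.

Iterating produces a set of failed pairs within distance $10R_k$ of $Q$. The separation ensures that these pairs are distinct. Let $P_k$ be the sum of $\prod\pi$ over all sets that can arise in this way, maximized over $Q$. It bounds the probability that a given tile is dirty, and

$$P_k\le R_k^4\,\pi_{\max(k-j_0,0)}+\bigl(R_k^4P_{k-j_0}\bigr)^{\lceil2\Lambda\rceil},\qquad P_j=0\ \text{ for }j<0 .$$

For small $\tau_0$, induction gives $P_k\le R_k^{-100\Lambda}$.

The last stage with clearings has $\tau_k\le\eta^{1/3}$. So it leaves a fault with probability at most $M^3\eta^{100}$. Every later failure has probability at most $e^{-c\log^2\eta}$, and there are at most $nM^3$ later pairs. Both contributions tend to zero.

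At the end, $s_a=0$ on all bonds. In the absence of faults, $h_a=V(\Theta_a)$ everywhere. This proves the Proposition. ∎

## VI. THE INFINITE SYSTEM

The averaged diagonal Green function of $H$ is the Stieltjes transform of a probability measure. For almost every $E$, its imaginary part at $E+iy$ is therefore bounded by some $C_E$ for all $y>0$. Fix such an $E\in I$.

Let $H_M$ be the torus Hamiltonian, and work on the event in the Proposition. Let $P$ project on the endpoints of open bonds, which make up at least half the sites. Then $\mathcal H=H_M-E-\Sigma$, where

$$\Sigma=P\Sigma P,\qquad\|\Sigma\|\le C\eta,\qquad\|PGP\|\le C/\eta .$$

At each such endpoint $x$, regularity and the Ward identity give

$$c\le\operatorname{Im}G_{xx}\le C\eta\|PG\delta_x\|_2^2 .$$

For $0<\delta<1$, let $\Pi$ be the spectral projection of $H_M$ on $[E-\delta\eta,E+\delta\eta]$. Put $Y=(H_M-E)^{-1}(1-\Pi)$. From $\mathcal HY=1-\Pi-\Sigma Y$ we obtain

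$$PG(1-\Pi)=(P+PG\Sigma)Y .$$

Let $\Pi'$ project on the range of $PG\Pi$. Then $\|(1-\Pi')PG\delta_x\|_2\le C\|Y\delta_x\|_2$, and so

$$c\le C\eta\|\Pi'PGP\delta_x\|_2^2+C\delta^{-2}\operatorname{Im}\langle x|(H_M-E-i\eta)^{-1}|x\rangle.\tag{28}$$

The first term sums over $x$ to at most $C\operatorname{rank}\Pi/\eta$.

Since $M\ge\eta^{-10}$, the Green functions of the torus and of $\mathbb Z^3$ at heights $\eta$ and $\delta\eta$ can be coupled to agree at the origin up to $o(1)$. Thus, for large $n$,

$$\mathbb E\operatorname{rank}\Pi\le2\delta\eta M^3(C_E+1).$$

Choose $\delta$ so small that the first term of (28) exceeds $c/2$ on an expected fraction at most $1/4$ of the sites. Translation invariance then gives $c_E>0$ such that

$$\mathbb P\bigl(\operatorname{Im}\langle0|(H-E-i\eta)^{-1}|0\rangle\ge c_E\bigr)\ge\tfrac18$$

along a sequence $\eta\to0$.

Boundary values exist for almost every pair of energy and sample. Hence, for almost every $E\in I$, the boundary value at the origin has positive imaginary part with positive probability. The event that this occurs at some site is translation invariant, so it has probability one. Fubini's theorem gives the first assertion of the Theorem.

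The imaginary boundary value at $x$ is $\pi$ times the density of the a.c. part of the spectral measure of $|x\rangle$. The second assertion follows.

*The case $w>0$.* Treat each site as an additional $1\times1$ block, with $\iota_x=\sqrt w\,|x\rangle$, $h_x=\theta_x$, $J_x=1$, $\tilde J_x=\varsigma$, and initially $m_x=wg_0$. Constants may now depend on $w$.

In Section III C this adds $\tau w^2\operatorname{Im}g_0$ to $\operatorname{Im}\zeta$. It also adds the Fourier transform of the site voltage as a seventh number in (6), and we set $u^f_x=f(x)$. The bound on $\|h_a\|$ was used only where the weight in the locality estimate varies across a block, which never happens for a site. A faulty site needs one insertion. All other steps apply as written. ∎

## VII. DISCUSSIONS

We have shown that the 3D tight-binding model retains extended states in a weak random magnetic field, with or without a scalar potential. As $\lambda\to0$, any energy interval in $(-6,6)$ without a.c. spectrum is confined to shrinking neighborhoods of $\pm6$ and $0$. This is a weak-field counterpart of the observation in Refs. [2,3] that the purely magnetic mobility edge lies near the band edge.

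The magnetic scatterers are handled by the pairing $\hat u=JuJ$ in (3). With it, the drift of the energy becomes $-\operatorname{Re}(\ell'u,\ell u)$, and the backward flow turns this into a square. No symmetry of the Green function is needed.

The band center is excluded only through the initial condition (R3), which fails there because of nesting. The argument does not exclude a singular spectral component in $I$, and it does not prove localization in the band tails. The completely random phases of Ref. [3], and the value and universality of $\nu$, remain beyond it.
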